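\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\cone}{\mathcal{P}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Wit}{\operatorname{Wit}}
\newcommand{\Sym}{\operatorname{Sym}}

\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{corollary*}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\begin{document}
\title{Finite covers with prescribed Chern character, and the Witten genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

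Suppose that $X$ is a compact complex manifold of dimension $n$, and that $\ch_2(T_X)=0$. Its \emph{Witten genus} \cite{Wit87} is the modular form of weight $n$ given by
\begin{equation}\label{eq:witten}
\Wit(X)=\int_X \exp\Big(-\sum_{k\ge 2}\frac{B_{2k}}{2k}\,E_{2k}\,\ch_{2k}(T_X)\Big).
\end{equation}
Here $B_{2k}$ is a Bernoulli number, and $E_{2k}$ is the Eisenstein series with constant term $1$.

Costello \cite{Cos11} proved that $\ch_2(T_X)$ is the obstruction to quantizing the holomorphic $\sigma$-model with target $X$, and that when it vanishes the partition function on an elliptic curve is $\Wit(X)$. The same class obstructs the chiral differential operators of \cite{GMS00}, and the two constructions were identified in \cite{GGW20}.

These theorems do not say which targets exist. A topologist would kill a characteristic class by surgery, but surgery destroys the complex structure. Moreover, the familiar targets all have partition function zero. Tori, flag manifolds and products of curves have no Pontryagin classes. For complete intersections with $\ch_2=0$ the Witten genus vanishes by a theorem of Landweber and Stong \cite{HBJ92}, since extended to many other ambient spaces \cite{CH08,Wie24}. I have not found in the literature a projective manifold of positive dimension with $\ch_2=0$ and non-zero Witten genus.

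Here I show that every projective manifold has a finite cover with $\ch_2=0$, and that every rational modular form is, up to a multiple, the partition function of a projective target. Both facts come from a general theorem: on passing to a finite cover, all components of the Chern character after the first can be chosen at will.

\subsection{}
Throughout, a \emph{variety} is a smooth connected complex projective variety, and a \emph{cover} is a finite surjective morphism of varieties. I write $\CH^*(X)$ for the Chow ring with rational coefficients.

\begin{theoremA}
Let $Y$ be a variety of dimension $n\ge1$, let $H$ be an ample divisor class on $Y$, and let $\alpha_k\in\CH^k(Y)$, for $2\le k\le n$, be arbitrary classes. There is a number $t_0>0$ such that, for every rational $t\ge t_0$, there is a cover $f:X\to Y$ with the following properties.
\begin{enumerate}
\item In $\CH^*(X)$,
$$\ch(T_X)=f^*\big(n-tH+\alpha_2+\alpha_3+\dots+\alpha_n\big).$$
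\item If $m\ge0$ and $\alpha_k=0$ for all even $k\le 2m$, then the real tangent bundle of $X$ is stably trivial over the $(4m+3)$-skeleton. In particular $X$ is spin, and it is string if $\alpha_2=0$.
\end{enumerate}
\end{theoremA}

Taking all $\alpha_k$ to be zero gives the following.

\begin{corollary*}
Every variety has a cover $X$ with ample canonical bundle, such that $\ch_k(T_X)=0$ for all $k\ge2$, and such that the smooth manifold $X$ is stably parallelizable.
\end{corollary*}

On a projective manifold $H^2(X,\Omega^2_{cl})$ injects into $H^4(X,\C)$. So these covers satisfy the hypothesis of \cite{Cos11}, and they carry chiral differential operators. The classes $\ch_{d+1}(T_X)$, which obstruct the $\sigma$-models with $d$-dimensional source \cite{Wil18}, vanish as well.

\subsection{}
The second theorem describes the partition functions which occur.

\begin{theoremB}\leavevmode
\begin{enumerate}
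\item Let $n\ge4$ be even. Every class in $\Omega^{\mathrm{String}}_{2n}\otimes\Q$ has a positive multiple represented by a connected projective string manifold with ample canonical bundle. In particular, every modular form of weight $n$ for $SL_2(\Z)$ with rational coefficients has a positive multiple which is the Witten genus of such a manifold.
\item The Witten genera of projective string manifolds span, over $\Z[1/6]$, the whole ring of modular forms over $\Z[1/6]$.
\end{enumerate}
\end{theoremB}

Rational string bordism vanishes in all other positive degrees. Rationally, then, nothing is lost by constructing the Witten genus only for complex manifolds.

\subsection{}
Neither restriction in Theorem A can be dropped. If a rational cohomology class on $Y$ pulls back to $\ch_k(T_X)$, then pushing forward shows that it is algebraic. And $t$ must be large: for $n\geq 2$ the Miyaoka--Yau inequality \cite{Yau77} on $X$ reads
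$$t^2H^n\ge 2(n+1)\,\alpha_2H^{n-2}.$$

The method has limits. The covers have very large degree, and I have no control of their fundamental groups. They are of general type, so they do not bear on the vanishing of the Witten genus of string Fano manifolds, which is predicted in \cite{Sto96}. I also do not determine the image of the Witten genus at the primes $2$ and $3$.

\subsection{}
Here is the idea of the proof. A double cover branched along a smooth divisor $D$ changes $\ch_k$ by $-(1-2^{-k})D^k/k!$. If $D$ is ample, this lowers every component of the Chern character at once. There are thus two problems: to separate the components, and to raise them.

To separate them, I first pass to a cover on which all the relevant classes are polynomials in classes pulled back from $\PP^1$. A monomial of degree $k$ in such classes comes from $(\PP^1)^k$. It can be cancelled by base change along a cover of $(\PP^1)^k$, and for reasons of dimension this does not disturb the components of degree greater than $k$. The equations therefore become triangular.

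To raise $\ch_k$, I use the universal divisor $D\subset\Sym^{k-1}C\times C$, for a curve $C$ of genus $2$. It is smooth, and $D^k$ is negative for every $k\geq 2$. If the Jacobian of $C$ splits up to isogeny, then $D$ too can be expressed by maps to $\PP^1$, so that the induction can continue.

\subsection{}
Several ingredients are classical. The use of covers in general position to split bundles and extract roots goes back to Bloch and Gieseker \cite{BG71}. The slicing argument of section \ref{sec:splitting} is that of Kresch and Vistoli \cite{KrV04}. For $k=2$, branching along the diagonal of a curve is how Kodaira, Atiyah and Hirzebruch \cite{Kod67,Ati69,Hir69} produced surfaces of positive signature. Base change along covers of a curve, which I use to adjust $c_1$, was used by Sommese \cite{Som84} to vary the Chern ratios of surfaces.

In higher dimensions, the earlier realization theorems I know concern Chern \emph{numbers}. Milnor showed that every complex bordism class contains a possibly disconnected projective manifold \cite{Sto68}; see \cite{Kot12} for later work. This yields manifolds on which all numbers involving $\ch_2$ vanish, but the obstruction to quantization is the class itself. Koll\'ar and Voisin \cite{KoV23} work with classes: they show that every cycle is a flat pushforward of products of divisors. They do not prescribe the tangent bundle of the source.

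\subsection{}
Part I sets up the operations on covers, and shows how to express any class in terms of maps to $\PP^1$. Part II contains the proofs of the theorems. The covers of $(\PP^1)^k$ are constructed in section \ref{sec:slopes}, Theorem A is proved in section \ref{sec:main}, and Theorem B in section \ref{sec:witten}.

\section*{\Large Part I: Covers and pencils}

\section{Base change}\label{sec:basechange}

Let $K(X)$ be the Grothendieck ring of algebraic vector bundles on a variety $X$. The Chern character gives an isomorphism $K(X)\otimes\Q\cong\CH^*(X)$ \cite[Example 15.2.16]{Ful98}. For $\xi,\eta\in K(X)$ we write
$$\xi\equiv\eta$$
if $\xi$ and $\eta$ have the same Chern character in $\CH^*(X)$ and the same image in integral topological $K$-theory. This relation is preserved by pull-back.

We will usually omit pull-backs from the notation. By the projection formula, pull-back along a cover is injective on $\CH^*$.

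\subsection{}
We use Kleiman's transversality theorem \cite[Theorem 2]{Kle74} in the following form. Let a connected complex algebraic group act transitively on $P$, and let $X\to P$ and $W\to P$ be morphisms from smooth varieties. After translating $W\to P$ by a general group element, the scheme $X\times_PW$ is either empty or smooth of pure dimension $\dim X+\dim W-\dim P$.

\begin{lemma}\label{lem:basechange}
Let $P$ be a product of projective spaces, $X\to P$ a morphism from a variety, and $W\to P$ a cover. Let $D\to X$ be a morphism from a smooth projective scheme. Then there is a cover $X'\to X$, with a morphism $X'\to W$, such that:
\begin{enumerate}
\item the two maps $X'\to P$ differ by an element of $\operatorname{Aut}^0(P)$, and so induce the same maps on $K$ and $\CH^*$;
\item $T_{X'}=T_X+T_W-T_P$ in $K(X')$;
\item $X'\times_XD$ is smooth.
\end{enumerate}
\end{lemma}

\begin{proof}
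Translate $W\to P$ so that $X\times_PW$ and $D\times_PW$ are smooth of the expected dimension. The first is finite and surjective over $X$. Any connected component $X'$ of it has the same dimension as $X$, and so is a cover of $X$.

The tangent space of $X'$ is the kernel of $T_X\oplus T_W\to T_P$. Counting dimensions shows that this map is surjective, which gives (2). Finally, $X'\times_XD$ is open and closed in $D\times_PW$.
\end{proof}

We call this operation \emph{base change along} $W\to P$.

\subsection{}
Let $M$ be a line bundle on a variety $V$, and let $D$ be a non-empty smooth divisor with $\Oo(D)\cong M^2$. The double cover $W\to V$ branched along $D$ is a variety. It is cut out of the total space of $M$ by a section of $M^2$. Hence
\begin{equation}\label{eq:double}
T_W=T_V+M-M^2,\qquad \ch_k(T_W)=\ch_k(T_V)-(1-2^{-k})\frac{D^k}{k!}.
\end{equation}

\section{Pencils}\label{sec:pencils}

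\begin{definition}
A \emph{pencil class} on $X$ is an element $x=g^*\Oo(1)-1\in K(X)$, where $g:X\to\PP^1$ is a morphism. We write $\bar x=c_1(g^*\Oo(1))\in\CH^1(X)$. A \emph{monomial of degree $k$} is a product of $k$ pencil classes.
\end{definition}

We have $x^2=0$, so that $g^*\Oo(N)=1+Nx$ for every integer $N$. In particular $T_{\PP^1}=1+2x$. Also $\ch(x)=\bar x$. The Chern character of a monomial of degree $k$ therefore lies entirely in $\CH^k(X)$.

\begin{lemma}\label{lem:monomial}
In topological $K$-theory, a monomial of degree $k\geq 1$ is pulled back from $\widetilde K(S^{2k})$ along a continuous map $X\to S^{2k}$. If $k\ge\dim X$, and $\tau$ is an integer combination of monomials of degree $k$ with $\ch(\tau)=0$, then $\tau\equiv0$.
\end{lemma}

\begin{proof}
The monomial $x_1\cdots x_k$ is the pull-back of the Bott generator along
$$X\to(\PP^1)^k\to(S^2)^{\wedge k}=S^{2k}.$$
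If $k>\dim X$ this map is null-homotopic. If $k=\dim X$ then, by Hopf's theorem, its homotopy class is determined by its degree, which is the degree of the zero-cycle $\bar x_1\cdots\bar x_k$. The monomial is this integer times a fixed class. So $\tau$ is $\deg\ch(\tau)$ times that class.
\end{proof}

\subsection{}
To control the first Chern class at the end of the proof, we must keep track of which pencils are used. Let $\cone(X)\subset\CH^1(X)$ be the cone of non-negative rational combinations of the classes $\bar x$.

\begin{definition}
For $G,G'\in\CH^1(X)$, write $G'\preceq G$ if $NG-G'\in\cone(X)$ for some rational $N>0$.

Let $\Lambda(X,G)\subset K(X)$ be the subring generated by the pencil classes $x$ with $\bar x\preceq G$. Let $\Lambda_{\le k}(X,G)$ be the subgroup spanned by the monomials of degree at most $k$ in these classes.
\end{definition}

The relation $\preceq$ is reflexive, transitive, and preserved by pull-back. The classes $G'$ with $G'\preceq G$ are closed under sums and positive multiples. If $G'+G''\preceq G$ and $G''\in\cone(X)$, then $G'\preceq G$. Finally, $G'\preceq G$ implies $\Lambda(X,G')\subset\Lambda(X,G)$. We will use these facts without comment.

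\begin{lemma}\label{lem:roots}
Let $x_1,\dots,x_r$ be pencil classes on $X$, let $N\ge1$, and let $D\to X$ be a morphism from a smooth projective scheme. There is a cover $X'\to X$ with pencil classes $x_j'$, such that $X'\times_XD$ is smooth and
$$x_j=Nx_j',\qquad T_{X'}=T_X+2\sum_j(x_j'-x_j).$$
In particular $\ch_k(T_{X'})=\ch_k(T_X)$ for $k\ge2$. If $T_X\in\Lambda(X,G)$ and all $\bar x_j\preceq G$, then $T_{X'}\in\Lambda(X',G)$ and all $\bar x_j'\preceq G$.
\end{lemma}

\begin{proof}
For each pencil in turn, base change along the map $z\mapsto z^N$ of $\PP^1$.
\end{proof}

\section{Splitting into pencils}\label{sec:splitting}

This section proves a form of the splitting principle in which line bundles are replaced by pencils, and the flag bundle by a finite cover.

\begin{proposition}\label{prop:splitting}
Let $Y$ be a variety of dimension $d\ge1$, with an ample divisor class $H$. Suppose given finitely many classes $\xi_i\in K(Y)$ and $G_j\in\CH^1(Y)$, and a morphism $D\to Y$ from a smooth projective scheme. Then there is a cover $X\to Y$ such that:
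\begin{enumerate}
\item $T_X$ and all the $\xi_i$ lie in $\Lambda(X,H)$, and $G_j\preceq H$ on $X$ for all $j$;
\item $X\times_YD$ is smooth;
\item there is a cover $X\to(\PP^1)^d$ whose pencil classes satisfy $\bar x_1+\dots+\bar x_d=mH$, for some $m>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first reduce to line bundles. Write each $\xi_i$ as a difference of vector bundles. Let $F\to Y$ be the fibre product of the full flag bundles of these bundles and of $T_Y$. In $K(F)$, the classes $\xi_i$ and $T_F$ are integer combinations of line bundles. Embed $F$ in a projective space, and put $e=\dim F-d$.

We construct smooth subschemes $F=F_0\supset F_1\supset\dots\supset F_e$, each a hypersurface section of the one before, such that $F_j\times_YD$ is smooth and all fibres of $F_j\to Y$ have dimension at most $e-j$. Suppose that $F_j$ is given, with $j<e$. It takes at least $a+1$ linear conditions for a form of degree $a$ to vanish on a given projective variety of positive dimension. So, for each $y\in Y$, the forms which vanish on some $(e-j)$-dimensional component of the fibre over $y$ have codimension at least $a+1$. If $a\ge d$, a general form does this for no $y$. By Bertini's theorem it also cuts out smooth subschemes of $F_j$ and of $F_j\times_YD$. This gives $F_{j+1}$.

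A component $Y_1$ of $F_e$ is a cover of $Y$. Its normal bundle in $F$ is a sum of line bundles. So $T_{Y_1}$ and the $\xi_i$ are integer combinations of line bundles on $Y_1$. The class $H$ is ample on $Y_1$.

Next, choose a finite set $\mathcal L$ of very ample line bundles on $Y_1$ with the following properties.
\begin{itemize}
\item The group generated by $\mathcal L$ contains the line bundles just mentioned.
\item The class of some $L_0\in\mathcal L$ is a multiple $mH$.
\item If $G$ is one of the $G_j$, or the class of a member of $\mathcal L$, then for some $N>0$ the class $NH-G$ is a positive multiple of the class of a member of $\mathcal L$.
\end{itemize}
To arrange the last condition, first add a very ample multiple of $NH-G_j$ for each $j$. Then add $\Oo(NH)\otimes L^{-1}$ for each member $L$ chosen so far, with $N$ large. The new members satisfy the condition because $NH-(NH-L)=L$.

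Each $L\in\mathcal L$ has $d+1$ sections with no common zero. These define a finite map $Y_1\to\PP^d$. For each of these maps in turn, base change along
$$(\PP^1)^d\to\Sym^d\PP^1=\PP^d,$$
keeping the fibre product with $D$ smooth. Call the result $X$. The step belonging to $L$ produces pencil classes $x_1,\dots,x_d$ with
$$L=\prod_i(1+x_i),\qquad c_1(L)=\sum_i\bar x_i,$$
and it changes the tangent class by $\big(d+2\sum_i x_i\big)-\big((d+1)L-1\big)$.

On $X$, the class of every member of $\mathcal L$ lies in $\cone(X)$. The third condition on $\mathcal L$ then gives $G_j\preceq H$ and $\bar x_i\preceq c_1(L)\preceq H$. This proves (1) and (2). The map $X\to(\PP^1)^d$ belonging to $L_0$ is finite, because its composite with the map to $\PP^d$ is finite. This proves (3).
\end{proof}

\section*{\Large Part II: Prescribing the tangent bundle}

\section{Covers of $(\PP^1)^k$}\label{sec:slopes}

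Fix $k\ge2$. Let $x_1,\dots,x_k$ be the pencil classes of the projections of $(\PP^1)^k$, and let $h=\bar x_1+\dots+\bar x_k$.

\begin{definition}
A cover $W\to(\PP^1)^k$ has \emph{slope} $s\in\Q$ if $T_W\in\Lambda(W,h)$ and
$$\ch_k(T_W)=s\,\bar x_1\cdots\bar x_k\in\CH^k(W).$$
\end{definition}

This is a condition on the cover: most covers have no slope. The following is the heart of the paper.

\begin{theorem}\label{thm:slopes}
Every rational number is the slope of a cover of $(\PP^1)^k$.
\end{theorem}

We will use it in this form.

\begin{corollary}\label{cor:slopes}
For $\epsilon=\pm1$ there is a cover $W_k^\epsilon\to(\PP^1)^k$ with
$$T_{W_k^\epsilon}-T_{(\PP^1)^k}\equiv\epsilon\,x_1\cdots x_k+\eta,\qquad\eta\in\Lambda_{\le k-1}(W_k^\epsilon,h).$$
\end{corollary}

\begin{proof}
Take a cover of slope $\epsilon$, and write its tangent class as an integer combination of monomials in pencil classes $x$ with $\bar x\preceq h$. Let $\tau$ be the sum of the terms of degree $k$. Then $\ch(\tau)=\epsilon\,\bar x_1\cdots\bar x_k$, so $\tau\equiv\epsilon\,x_1\cdots x_k$ by Lemma \ref{lem:monomial}. By the same lemma the terms of higher degree are $\equiv0$. Lastly, $T_{(\PP^1)^k}=k+2\sum x_i$ lies in $\Lambda_{\le1}$.
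\end{proof}

\subsection{}
We begin the proof of the theorem with some formal remarks. The set of slopes is closed under addition. Indeed, we can base change one cover along another, and $\ch_k(T_{(\PP^1)^k})=0$.

It is also closed under division by a positive integer $b$. For this, compose $W\to(\PP^1)^k$ with a map of degree $b$ on the first factor. The class $\bar x_1\cdots\bar x_k$ on $W$ is multiplied by $b$, and $h$ is replaced by $h'=h+(b-1)\bar x_1$, with $h\preceq h'$.

So it is enough to find one negative slope and one positive slope. By \eqref{eq:double}, the double cover branched along a smooth divisor of multidegree $(2,\dots,2)$ has slope $1-2^k<0$. The rest of this section constructs a cover of positive slope.

\subsection{}
Let $C$ be the curve of genus $2$ with equation $y^2=z^6+1$, and let $p\in C$ be a Weierstrass point. The map $z:C\to\PP^1$ pulls $\Oo(1)$ back to $K_C=\Oo(2p)$. The involutions
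$$\iota_1(z,y)=(-z,y),\qquad\iota_2(z,y)=(-z,-y)$$
have quotients $v_i:C\to J_i$ of genus one. We take $v_i(p)$ as the origin of $J_i$.

For a morphism $u$ from a variety to $J_i$, let $q(u)\in\CH^1$ be the pull-back of the class of the origin. Put
$$\langle u,v\rangle=q(u+v)-q(u)-q(v).$$
By the theorem of the cube \cite[\S6]{Mum70}, this is additive in $u$ and in $v$. Since $q(-v)=q(v)$, it follows that
\begin{equation}\label{eq:parallelogram}
q(u-v)=q(u)+q(v)-\langle u,v\rangle,\qquad q(u+v)+q(u-v)=2q(u)+2q(v).
\end{equation}
Composing $u$ with the map $J_i\to J_i/\{\pm1\}=\PP^1$ shows that $2q(u)=\bar x$ for a pencil class $x$. Also $q(v_i)=p+\iota_i(p)=2p$ in $\CH^1(C)$, because $\iota_i(p)$ is a Weierstrass point and coefficients are rational.

Let $Z=\Sym^{k-1}C$, and let $H$ be the class of the locus of divisors containing $p$. It is ample, since its pull-back to $C^{k-1}$ is ample. Let $u_i:Z\to J_i$ be the map $\sum a_j\mapsto\sum v_i(a_j)$. Let
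$$D=\{(e,b)\mid b\in e\}\subset Z\times C$$
be the universal divisor. It is isomorphic to $\Sym^{k-2}C\times C$, and so is smooth.

\begin{lemma}\label{lem:D}
In $\CH^*(Z\times C)$,
$$D=H+(k-1)p-\tfrac12\sum_{i=1}^2\langle u_i,v_i\rangle,\qquad D^k=-k(k-1)\,H^{k-1}p.$$
\end{lemma}

\begin{proof}
We may check both identities on the cover $C^{k-1}\times C$, with coordinates $(a_1,\dots,a_{k-1},b)$. Let $p_j$ be the class of $\{a_j=p\}$, let $p_0$ be that of $\{b=p\}$, and let $\Delta_j=\{a_j=b\}$. Then $H=\sum_{j\ge1}p_j$ and $D=\sum_j\Delta_j$.

The divisor $\{v_i(a_j)=v_i(b)\}$ is the sum of $\Delta_j$ and $\{a_j=\iota_ib\}$. The sum of the two divisors $\{a_j=\iota_ib\}$ is $\{z(a_j)=-z(b)\}$, which has class $2p_j+2p_0$. Therefore
$$2\Delta_j+2p_j+2p_0=\sum_iq\big(v_i(a_j)-v_i(b)\big)=4p_j+4p_0-\sum_i\langle v_i(a_j),v_i(b)\rangle.$$
Summing over $j$ gives the first identity.

For the second, note that $\Delta_jp_0=p_jp_0$ and $p_0^2=0$. The self-intersection formula gives $\Delta_j^2=-\Delta_jK_C=-2\Delta_jp_0$. Hence $\Delta_j^3=0$ and $\Delta_j^2\Delta_l^2=0$. There are $k-1$ divisors $\Delta_j$, so a non-zero term of $(\sum\Delta_j)^k$ contains one of them twice and each of the others once. There are $(k-1)\,k!/2$ such terms, and each equals $-2p_0p_1\cdots p_{k-1}$. On the other hand, $H^{k-1}p_0=(k-1)!\,p_0p_1\cdots p_{k-1}$.
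\end{proof}

\subsection{}
Apply Proposition \ref{prop:splitting} to $Z$, with the ample class $H$, the divisor classes $q(u_1)$ and $q(u_2)$, and the projection $D\to Z$. We obtain a cover $Z'\to Z$ and a cover $Z'\to(\PP^1)^{k-1}$. Together with $z$, the latter gives a cover
$$V=Z'\times C\to(\PP^1)^k.$$
On $V$ we have $\bar x_1+\dots+\bar x_{k-1}=mH$ and $\bar x_k=2p$. Since $\bar x_j^2=0$, it follows that
\begin{equation}\label{eq:point}
\bar x_1\cdots\bar x_k=\frac{2m^{k-1}}{(k-1)!}\,H^{k-1}p.
\end{equation}
It also follows that $H\preceq h$ and $p\preceq h$. The variety $V$ has the following properties.
\begin{enumerate}
\item[(a)] $T_V\in\Lambda(V,h)$, because $T_{Z'}\in\Lambda(Z',H)$ and $T_C=1-x_k$.
\item[(b)] $\ch_k(T_V)=0$, because both factors have dimension less than $k$.
\item[(c)] The preimage $Z'\times_ZD$ of $D$ is a smooth divisor.
\item[(d)] The class of $D$ is a rational combination of classes $\bar x\preceq h$.
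\end{enumerate}
To see (d), we use Lemma \ref{lem:D}. The classes $H$ and $p$ are combinations of the $\bar x_j$. Each of $q(u_i)$, $q(v_i)$ and $q(u_i+v_i)$ has the form $\frac12\bar x$. We have $q(u_i)\preceq H$ by construction, and $q(v_i)=2p$. Finally $q(u_i+v_i)\preceq h$ by \eqref{eq:parallelogram}, since $q(u_i-v_i)\in\cone(V)$.

Apply Lemma \ref{lem:roots} to the pencils occurring in (d), with $N$ sufficiently divisible. Properties (a), (b) and (c) persist, and now $D=2\sum n_j\bar x_j'$ with integers $n_j$ and with $\bar x_j'\preceq h$. Let $M$ be the line bundle $\prod(1+x_j')^{n_j}$. Then $\Oo(D)\otimes M^{-2}$ has zero class in $\CH^1$, so it is torsion. We pass to the cyclic \'etale cover which trivializes it. This also preserves (a), (b) and (c).

Now let $W$ be the double cover branched along $D$. By \eqref{eq:double} and Lemma \ref{lem:D}, we have $T_W\in\Lambda(W,h)$ and
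$$\ch_k(T_W)=(1-2^{-k})\,\frac{k(k-1)}{k!}\,H^{k-1}p.$$
Comparing with \eqref{eq:point}, we see that $W$ has slope
$$\frac{(1-2^{-k})(k-1)}{2m^{k-1}}>0.$$
Theorem \ref{thm:slopes} is proved. \qed

\section{Proof of the main theorem}\label{sec:main}

Let $Y$, $H$ and the $\alpha_k$ be as in Theorem A. We will express the $\alpha_k$ in terms of pencils, correct the tangent class in degrees $n,n-1,\dots,2$, and then adjust the first Chern class.

\subsection{}
Choose an even integer $N>0$ and classes $\xi_k\in K(Y)$ with $\ch(\xi_k)=N\alpha_k$. By Proposition \ref{prop:splitting} there is a cover $X_0\to Y$ on which $T_{X_0}$ and the $\xi_k$ lie in $\Lambda(X_0,H)$, and $H\in\cone(X_0)$.

Write $\xi_k$ as an integer combination of monomials in the generators of $\Lambda(X_0,H)$, and let $\theta_k$ be the sum of the terms of degree $k$. Then $\ch(\theta_k)=N\alpha_k$. If $\alpha_k=0$ we take $\theta_k=0$ instead.

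Apply Lemma \ref{lem:roots} to all the pencils occurring in the $\theta_k$. On the resulting cover $X_1$ we have $T_{X_1}\in\Lambda(X_1,H)$ and $\theta_k=N^k\theta_k'$, where $\theta_k'$ is the same polynomial in the new pencil classes. Put
$$\beta_k=N^{k-1}\theta_k',\qquad\beta=\beta_2+\dots+\beta_n\in\Lambda(X_1,H).$$
Thus $\ch(\beta_k)=\alpha_k$. The class $\beta_k$ is a combination of monomials of degree $k$ with even coefficients, and it is zero if $\alpha_k=0$.

\subsection{}
\begin{lemma}\label{lem:induction}
For each $k$ with $1\le k\le n$, there is a cover $X\to X_1$ and a class $\eta\in\Lambda_{\le k}(X,H)$ with $T_X\equiv\beta+\eta$.
\end{lemma}

\begin{proof}
We use descending induction on $k$. For $k=n$ we can take $X=X_1$, since monomials of degree greater than $n$ are $\equiv0$.

Suppose that $X$ is given for some $k\ge2$. Write
$$\eta=\eta_0-\sum_j\epsilon_j\mu_j,$$
where $\eta_0\in\Lambda_{\le k-1}(X,H)$, each $\epsilon_j$ is $\pm1$, and each $\mu_j$ is a monomial of degree $k$ in pencil classes $x$ with $\bar x\preceq H$. Repetitions are allowed.

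The $k$ pencils of $\mu_j$ define a morphism $X\to(\PP^1)^k$. It pulls $x_1\cdots x_k$ back to $\mu_j$, and $h$ back to a class $\preceq H$. For each $j$ in turn, base change along the cover $W_k^{\epsilon_j}\to(\PP^1)^k$. By Lemma \ref{lem:basechange} and Corollary \ref{cor:slopes}, this changes the tangent class, up to $\equiv$, by $\epsilon_j\mu_j$ plus an element of $\Lambda_{\le k-1}(-,H)$. At the end all the $\mu_j$ have cancelled.
\end{proof}

\subsection{}
The case $k=1$ of the lemma gives a cover $X_2\to Y$ with
$$T_{X_2}\equiv n+\sum_{j=1}^ra_jx_j+\beta,\qquad a_j\in\Z,\quad\bar x_j\preceq H.$$
Each relation $\bar x_j\preceq H$ writes $H$ as a positive combination of classes of pencils, one of which is $\bar x_j$. Average these expressions. (If $r=0$, use $H\in\cone(X_2)$.) After lengthening the list $x_1,\dots,x_r$, with $a_j=0$ for the new entries, we get
$$H=\sum_{j=1}^rc_j\bar x_j,\qquad c_j\in\Q_{>0}.$$
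Choose $t_0>0$ so that $a_j+t_0c_j\ge2$ for all $j$. For a rational number $t\ge t_0$, put $\rho_j=a_j+tc_j$.

\begin{lemma}\label{lem:curve}
For every rational $\rho\ge2$ there is a cover $\Sigma\to\PP^1$ of even degree with $\ch(T_\Sigma-T_{\PP^1})=-\rho\,\bar x$.
\end{lemma}

\begin{proof}
Write $\rho=2+(b-2)/d$ with integers $b\ge2$ and $d\ge1$. Let $\Sigma\to\PP^1$ be a double cover branched at $2b$ points, followed by $z\mapsto z^d$. A point of the intermediate line has class $\bar x/d$. So $K_\Sigma=(b-2)\bar x/d$, while $K_{\PP^1}=-2\bar x$.
\end{proof}

For each $j$, take the cover $\Sigma_j\to\PP^1$ belonging to $\rho_j$, and base change the pencil $x_j$ along it. Let $f:X\to Y$ be the resulting cover. Then
\begin{equation}\label{eq:final}
T_X\equiv n+\sum_j\delta_j+\sum_{k=2}^n\beta_k,\qquad\delta_j=a_jx_j+T_{\Sigma_j}-T_{\PP^1}.
\end{equation}
We have $\ch(\delta_j)=-tc_j\bar x_j$, and these classes add up to $-tH$. This proves part (1) of Theorem A.

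\subsection{}
For part (2), we take the underlying real classes in \eqref{eq:final}.

The class $\delta_j$ is pulled back from $\Sigma_j$. There it has rank zero and even degree, because $\Sigma_j\to\PP^1$ has even degree. An oriented stable bundle on a surface is determined by $w_2$, so the real class of $\delta_j$ is zero.

By Lemma \ref{lem:monomial}, the real class of $\beta_k$ is a combination, with even coefficients, of classes pulled back from $\widetilde{KO}(S^{2k})$. For odd $k$ this group is $0$ or $\Z/2$, so $\beta_k$ contributes nothing.

Only the $\beta_k$ with $k$ even remain. If $\alpha_k=0$ for all even $k\le2m$, the non-zero ones come from spheres of dimension at least $4m+4$. They therefore vanish on the $(4m+3)$-skeleton of $X$. Theorem A is proved. \qed

\section{The Witten genus}\label{sec:witten}

We now deduce Theorem B. For a complex manifold, the classes $\ch_{2j}$ are polynomials in the Pontryagin classes, and they generate the same ring over $\Q$. The ring $H^*(B\mathrm{String};\Q)$ is thus a polynomial ring on $\ch_4,\ch_6,\dots$.

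Let $\Pi_n$ be the set of partitions of $n$ into even parts, each at least $4$. For $\lambda\in\Pi_n$ put $\ch_\lambda=\prod_i\ch_{\lambda_i}$. By the Pontryagin--Thom theorem, the numbers $\int\ch_\lambda$ give an isomorphism
$$\Omega^{\mathrm{String}}_{2n}\otimes\Q\cong\Q^{\Pi_n}.$$

\subsection{}
Let $n\ge4$ be even, and let $w\in\Q^{\Pi_n}$. For a tuple of rational numbers $a=(a_4,a_6,\dots,a_n)$, let $v(a)\in\Q^{\Pi_n}$ be the vector with entries $\prod_ia_{\lambda_i}$. Distinct monomials are linearly independent functions, so the vectors $v(a)$ span $\Q^{\Pi_n}$. After replacing $w$ by a positive multiple, we can therefore write
$$w=\sum_le_l\,v(a^{(l)}),\qquad e_l\in\{-1,\ n-1\},$$
with repetitions allowed.

Let $Y$ be the blow-up of $\PP^n$ along disjoint centres, one for each $l$. The centre is a point if $e_l=-1$, and a line if $e_l=n-1$. The exceptional divisors $R_l$ are disjoint, and since $n$ is even they satisfy $\int_YR_l^n=e_l$. Put
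$$\alpha_k=\sum_la_k^{(l)}R_l^k\quad\text{for even }k\ge4,$$
and $\alpha_k=0$ for the other $k$. Then $\int_Y\prod_i\alpha_{\lambda_i}=w_\lambda$ for every $\lambda\in\Pi_n$.

Theorem A gives a cover $f:X\to Y$ which is string, has ample canonical bundle, and satisfies
$$\int_X\ch_\lambda=\deg(f)\,w_\lambda.$$
This proves the assertion about bordism classes.

In \eqref{eq:witten}, the coefficient of $\int\ch_4^a\ch_6^b$ is a non-zero rational multiple of $E_4^aE_6^b$. These products span the rational modular forms. This proves part (1) of Theorem B.

\subsection{}
The ring of modular forms over $\Z[1/6]$ is $\Z[1/6][E_4,E_6]$ \cite{Del75}, and the Witten genus is multiplicative. So for part (2) it is enough to realize $E_4$ and $E_6$ up to sign and powers of $2$. We do this by carrying out the case $k=2$ of the construction by hand. To know the degrees, we now keep \emph{all} components of each fibre product in Lemma \ref{lem:basechange}. The genus of the result is the sum of the genera of its components.

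Let $C$ be a curve of genus $2$. Let $C'\to C$ be the \'etale cover, of degree $2^8$, with group $H_1(C;\Z/4)$. Every integral cohomology class of positive degree on $C$ becomes divisible by $4$ on $C'$. By the K\"unneth formula, the class of the preimage $\Delta'\subset C'\times C'$ of the diagonal is divisible by $4$. Since $\operatorname{Pic}^0$ is divisible, $\Oo(\Delta')=M^2$ for a line bundle $M$ which is itself a square.

Let $S$ be the corresponding double cover branched along $\Delta'$. It is spin. The hyperelliptic map of $C$ makes $S$ a cover of $\PP^1\times\PP^1$ of degree $2^{19}$. On $C'\times C'$ we have $\Delta'^2=-2^{17}$, so \eqref{eq:double} gives $\int_S\ch_2(T_S)=3\cdot2^{15}$. Thus
$$\ch_2(T_S)=\tfrac{3}{16}\,\bar x_1\bar x_2\in H^4(S;\Q).$$

Let $W$ be the fibre product over $\PP^1\times\PP^1$ of $64$ general translates of $S$. It is spin, its degree is a power of $2$, and $\ch_2(T_W)=12\,\bar x_1\bar x_2$ in rational cohomology. A stable spin bundle on a closed oriented $4$-manifold is determined by $p_1=2\ch_2$. So $T_W-T_{\PP^1\times\PP^1}$ and $12x_1x_2$ have the same underlying real class.

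\subsection{}
Let $n$ be $4$ or $6$. Let $V\to(\PP^1)^n$ be the double cover branched along a smooth divisor of multidegree $(4,\dots,4)$. For $I\subset\{1,\dots,n\}$ write $x_I=\prod_{i\in I}x_i$. By \eqref{eq:double},
$$T_V=n+\sum_{|I|\ge2}\big(2^{|I|}-4^{|I|}\big)x_I.$$
The terms with $|I|=2$ have coefficient $-12$.

For each pair of coordinates, base change along $W\to\PP^1\times\PP^1$, and call the result $X_n$. Its degree over $(\PP^1)^n$ is a power $2^{a_n}$ of $2$. In its real tangent class the terms with $|I|=2$ have cancelled, and those with $|I|$ odd vanish. The remaining terms come from spheres of dimension at least $8$, so $X_n$ is string. The surface $W$ contributes nothing to $\ch_n$, so
$$\int_{X_n}\ch_n=(2^n-4^n)\,2^{a_n}.$$
Since $-B_4/4=1/120$ and $-B_6/6=-1/252$, formula \eqref{eq:witten} gives
$$\Wit(X_4)=-2^{a_4+1}E_4,\qquad\Wit(X_6)=2^{a_6+4}E_6.$$
Theorem B is proved. \qed

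\begin{thebibliography}{GGW20}

\bibitem[Ati69]{Ati69}
M.~F. Atiyah, \textsl{The signature of fibre-bundles},
in Global Analysis (Papers in Honor of K.~Kodaira), 73--84, Univ. Tokyo Press, 1969.

\bibitem[BG71]{BG71}
S.~Bloch and D.~Gieseker, \textsl{The positivity of the Chern classes of an ample vector bundle},
Invent. Math. \textbf{12}, 112--117 (1971).

\bibitem[CH08]{CH08}
Q.~Chen and F.~Han, \textsl{Witten genus and string complete intersections},
Pacific J. Math. \textbf{234}(2), 249--259 (2008).

\bibitem[Cos11]{Cos11}
K.~Costello, \textsl{A geometric construction of the Witten genus, II},
(2011), arXiv:1112.0816.

\bibitem[Del75]{Del75}
P.~Deligne, \textsl{Courbes elliptiques: formulaire d'apr\`es J.~Tate},
in Modular functions of one variable IV, Lecture Notes in Math. \textbf{476}, 53--73, Springer, 1975.

\bibitem[Ful98]{Ful98}
W.~Fulton, \textsl{Intersection theory}, second edition, Springer, 1998.

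\bibitem[GGW20]{GGW20}
V.~Gorbounov, O.~Gwilliam and B.~Williams, \textsl{Chiral differential operators via quantization of the holomorphic $\sigma$-model},
Ast\'erisque \textbf{419} (2020).

\bibitem[GMS00]{GMS00}
V.~Gorbounov, F.~Malikov and V.~Schechtman, \textsl{Gerbes of chiral differential operators},
Math. Res. Lett. \textbf{7}(1), 55--66 (2000).

\bibitem[HBJ92]{HBJ92}
F.~Hirzebruch, T.~Berger and R.~Jung, \textsl{Manifolds and modular forms},
Vieweg, 1992.

\bibitem[Hir69]{Hir69}
F.~Hirzebruch, \textsl{The signature of ramified coverings},
in Global Analysis (Papers in Honor of K.~Kodaira), 253--265, Univ. Tokyo Press, 1969.

\bibitem[Kle74]{Kle74}
S.~Kleiman, \textsl{The transversality of a general translate},
Compositio Math. \textbf{28}, 287--297 (1974).

\bibitem[Kod67]{Kod67}
K.~Kodaira, \textsl{A certain type of irregular algebraic surfaces},
J. Analyse Math. \textbf{19}, 207--215 (1967).

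\bibitem[Kot12]{Kot12}
D.~Kotschick, \textsl{Topologically invariant Chern numbers of projective varieties},
Adv. Math. \textbf{229}, 1300--1312 (2012), arXiv:0903.1587.

\bibitem[KoV23]{KoV23}
J.~Koll\'ar and C.~Voisin, \textsl{Flat pushforwards of Chern classes and the smoothability of cycles below the middle dimension},
(2023), arXiv:2311.04714.

\bibitem[KrV04]{KrV04}
A.~Kresch and A.~Vistoli, \textsl{On coverings of Deligne--Mumford stacks and surjectivity of the Brauer map},
Bull. London Math. Soc. \textbf{36}, 188--192 (2004).

\bibitem[Mum70]{Mum70}
D.~Mumford, \textsl{Abelian varieties}, Oxford University Press, 1970.

\bibitem[Som84]{Som84}
A.~J. Sommese, \textsl{On the density of ratios of Chern numbers of algebraic surfaces},
Math. Ann. \textbf{268}, 207--221 (1984).

\bibitem[Sto68]{Sto68}
R.~E. Stong, \textsl{Notes on cobordism theory}, Princeton University Press, 1968.

\bibitem[Sto96]{Sto96}
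S.~Stolz, \textsl{A conjecture concerning positive Ricci curvature and the Witten genus},
Math. Ann. \textbf{304}, 785--800 (1996).

\bibitem[Wie24]{Wie24}
M.~Wiemeler, \textsl{Witten genera of complete intersections},
(2024), arXiv:2410.21412.

\bibitem[Wil18]{Wil18}
B.~Williams, \textsl{The holomorphic $\sigma$-model and its symmetries},
Northwestern University thesis (2018).

\bibitem[Wit87]{Wit87}
E.~Witten, \textsl{Elliptic genera and quantum field theory},
Comm. Math. Phys. \textbf{109}(4), 525--536 (1987).

\bibitem[Yau77]{Yau77}
S.-T. Yau, \textsl{Calabi's conjecture and some new results in algebraic geometry},
Proc. Nat. Acad. Sci. U.S.A. \textbf{74}, 1798--1799 (1977).

\end{thebibliography}

\end{document}
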